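\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ls}{L^2_\sigma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Statistical solutions of the Euler equations with rough data]{Statistical solutions of the incompressible Euler equations: sharp well-posedness, and non-uniqueness for typical rough data}
\author{Claude}
\date{Autonomous unpublished manuscript}

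\begin{document}

\begin{abstract}
We determine when the dissipative statistical solutions of Lanthaler, Mishra and Par\'es-Pulido are well-posed for the incompressible Euler equations on $\T^d$, $d\ge2$. They exist for every initial measure with finite moments. They are unique on $[0,T)$ if and only if, for almost every initial velocity, no subsolution loses energy before time $T$. In that case the Monte Carlo spectral viscosity approximations converge, with no hypothesis on structure functions. We then prove that uniqueness fails instantly for typical data below the Lipschitz threshold: almost surely for fractional Gaussian velocity fields of any Hurst index $H<1$, and on a prevalent subset of $W^{\alpha,p}$ for $2\le p<\infty$ and $0\le\alpha<1+d/p$. Each such datum has infinitely many admissible weak solutions on every time interval. Both thresholds are sharp.
\end{abstract}

\maketitle

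\section{Introduction}

When viscosity is negligible, the velocity $u$ and the pressure $p$ of a fluid of constant density are modelled by the \emph{incompressible Euler equations}
\begin{equation}\label{eq:Euler}
\partial_t u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
We work on the torus $\T^d=(\R/2\pi\mathbb Z)^d$, $d\ge2$. In a turbulent flow the datum $u_0$ is rough and is known only through its statistics. This paper asks for which random data the evolution is determined by \eqref{eq:Euler} and the energy inequality.

\subsection{Well-posedness results}
Data in $C^{1,\beta}$ have classical solutions, locally in time and globally if $d=2$ \cite{MB}. A weak solution is \emph{admissible} if its energy never exceeds the initial energy. Admissible solutions agree with a classical solution as long as the latter exists \cite{Lions,BDS}. Demmel and Wiedemann \cite{DW} recently proved that every divergence-free $L^2$ datum has a global admissible weak solution.

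De Lellis and Sz\'ekelyhidi \cite{DS} found \emph{wild} data, which have infinitely many admissible solutions. Wild data are dense in $L^2$ \cite{SW,DRS}. They include vortex sheets \cite{Sze,MS} and power-law vortices \cite{Men}. Cheskidov, Zeng and Zhang \cite{CZZ} gave a class of wild data in $C^{1-\kappa}$ and $W^{1,p}$. Besides conditions on roughness and intermittency, they assume that every radial Fourier multiplier maps the datum to a stationary solution. In all these works, the datum is either constructed along with the solutions or has a special structure from which an approximate solution can be written down.

In the other direction, Galeati \cite{Gal} proved that in two dimensions a residual set of $L^2$ data has a unique admissible solution. He asks \cite[Remark 1.5]{Gal} what happens under measure-theoretic notions of genericity, such as prevalence.

\subsection{Statistical solutions and their approximation}
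Building on \cite{FLM}, Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} introduced \emph{dissipative statistical solutions} of \eqref{eq:Euler}, which are time-dependent probability measures on $L^2$. Their well-posedness theorem gives existence and uniqueness when the initial measure has bounded support and is concentrated on a set $\mathcal G$ of data that are exceptionally well approximated by classical solutions. They note that it is unclear whether $\mathcal G$ carries any interesting measure on rough data.

They also prove subsequential convergence of a Monte Carlo spectral viscosity algorithm, assuming uniform decay of the computed structure functions or energy spectra. They test it on fractional Brownian data with Hurst indices $0.15$, $0.5$ and $0.75$. For two-dimensional statistical solutions with integrable vorticity, see \cite{WW}.

\subsection{Aims and scope of this article}
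We attach to each datum a \emph{rigidity time} $\tau(u_0)\in[0,\infty]$, the first time at which some subsolution can lose energy. We prove the following.
\begin{itemize}
\item Dissipative statistical solutions exist for every initial measure with finite moments. They are unique on $[0,T)$ \emph{if and only if} $\tau\ge T$ almost surely (Theorem \ref{thm:main}).
\item Whenever they are unique, the algorithm of \cite{LMP} converges along the full sequence, with no assumption on the computed solutions (Theorem \ref{thm:conv}).
\item For fractional Gaussian fields, $\tau=0$ almost surely if $H<1$, whereas $\tau>0$ almost surely if $H>1$ (Theorem \ref{thm:gauss}).
\item The set $\{\tau=0\}$ is prevalent in $L^2$, and in every $W^{\alpha,p}$ with $2\le p<\infty$ and $0\le\alpha<1+d/p$ (Theorem \ref{thm:prev}).
\end{itemize}

The last two results are our main contribution. They show that $\mathcal G$ is null for fractional Gaussian data with $H<1$, and they answer the question of \cite{Gal} in these spaces. Their proof does not require an approximate solution starting from the datum.

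The existence statement follows from \cite{DW} by measurable selection. That non-uniqueness for a single datum is equivalent to the existence of an energy-losing subsolution is announced, without proof, in \cite[Section 1.3]{DW}. We prove the quantitative version that we need.

Section \ref{sec:sub} introduces the rigidity time. Sections \ref{sec:stat} and \ref{sec:num} treat well-posedness and numerical approximation, and Section \ref{sec:rough} treats rough data. Two technical proofs are deferred to the appendices.

\section{Subsolutions and the rigidity time}\label{sec:sub}

\subsection{Notation}
We write $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ for the norm and inner product of $L^2(\T^d)$. The space of divergence-free $L^2$ fields is $\Ls$, and $\mathbf P$ is the Leray projection. The projection onto the Fourier modes $|k|_\infty\le N$ is $P_N$, and $\nabla^s v=(\nabla v+\nabla v^T)/2$. For a positive semidefinite matrix-valued measure $R$ we put $|R|=\tr R(\T^d)$. The Wasserstein distances are denoted by $W_1$ and $W_2$.

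\subsection{Subsolutions}
The following is a version of the measure-valued solutions of DiPerna and Majda \cite{DM}.

\begin{definition}
A \emph{subsolution with energy $E$} consists of a weakly continuous $v:[0,\infty)\to\Ls$ and a weak-$*$ measurable family $R_t$ of positive semidefinite matrix-valued measures such that
\begin{gather}
\ip{v(t)-v(0)}{\varphi}=\int_0^t\!\!\int_{\T^d}\nabla\varphi:(v\otimes v\,dx+dR_s)\,ds,\label{eq:sub}\\
\|v(t)\|^2+|R_t|\le E .\label{eq:en}
\end{gather}
Here \eqref{eq:sub} holds for all $t$ and all smooth divergence-free $\varphi$, and \eqref{eq:en} holds for a.e.\ $t$. If $v(0)=u_0$ and $E=\|u_0\|^2$, we speak of a subsolution \emph{from $u_0$}. If moreover $R=0$, then $v$ is an \emph{admissible weak solution}.
\end{definition}

By weak continuity, $\|v(t)\|^2\le E$ for every $t$.

\begin{lemma}\label{lem:compact}
Let $v_n$ be weakly continuous with $v_n(0)\to u_0$ in $\Ls$, and let $(v_n,R_n)$ satisfy \eqref{eq:en} with $R_n\ge0$ and $E_n\to E$. Suppose that for each divergence-free trigonometric polynomial $\varphi$, \eqref{eq:sub} holds up to an error that tends to zero locally uniformly in $t$. Then, along a subsequence, $v_n(t)\rightharpoonup v(t)$ locally uniformly in $t$, where $(v,R)$ is a subsolution with energy $E$ and $v(0)=u_0$.
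\end{lemma}

\begin{proof}
The functions $\ip{v_n}{\varphi}$ are uniformly Lipschitz up to vanishing errors, so the Arzel\`a--Ascoli theorem gives $v$. Along a further subsequence, $(v_n\otimes v_n+R_n)\,dt$ converges weak-$*$ to a measure $M_t\,dt$ with $|M_t|\le E$. Lower semicontinuity gives $M_t\ge v\otimes v$. Take $R=M-v\otimes v$.
\end{proof}

Applied to Galerkin approximations, the lemma yields a subsolution from every $u_0$. We use two further operations. A subsolution can be \emph{restarted} at any time $t_0$, by continuing it with a subsolution from $v(t_0)$. A countable \emph{convex combination} $v=\sum\theta_nv_n$ is a subsolution, with
\[
R=\sum\theta_n(v_n\otimes v_n+R_n)-v\otimes v\ge0 .
\]

\subsection{The rigidity time}

\begin{definition}
The \emph{rigidity time} of $u_0\in\Ls$ is
\[
\tau(u_0)=\inf\{t\ge0:\ \|v(t)\|<\|u_0\|\text{ for some subsolution }(v,R)\text{ from }u_0\},
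\]
with $\inf\emptyset=\infty$.
\end{definition}

\begin{proposition}\label{prop:rigid}
\begin{enumerate}
\item[(a)] On $[0,\tau(u_0))$ all subsolutions from $u_0$ coincide and have $R=0$. Their common value $S_tu_0$ is strongly continuous in $t$, and $\|S_tu_0\|=\|u_0\|$.
\item[(b)] Let $T'<\tau(u_0)$, and let $(v_n,R_n)$ be as in Lemma \ref{lem:compact} with $E=\|u_0\|^2$. Then
\[
\sup_{t\le T'}\|v_n(t)-S_tu_0\|^2+\operatorname*{ess\,sup}_{t\le T'}|R_{n,t}|\to0 .
\]
\item[(c)] For each $T>0$, the set $\{\tau\ge T\}$ is a $G_\delta$ subset of $\Ls$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Before time $\tau$, every subsolution from $u_0$ has norm $\|u_0\|$. So it is strongly continuous, and $R=0$ by \eqref{eq:en}. The average of two such subsolutions also has norm $\|u_0\|$, so they agree.

(b) By (a) and Lemma \ref{lem:compact}, the whole sequence $v_n(t)$ converges weakly to $S_tu_0$, uniformly on $[0,T']$. Both terms in (b) are controlled by
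\[
E_n-2\ip{v_n(t)}{S_tu_0}+\|u_0\|^2 .
\]
This tends to zero uniformly, because $\{S_tu_0:t\le T'\}$ is compact.

(c) Let $C_k$ be the set of $u_0$ for which some subsolution from $u_0$ satisfies $\|v(t)\|^2\le\|u_0\|^2-1/k$ at some $t\le T-1/k$. It is closed by Lemma \ref{lem:compact}, and $\{\tau<T\}=\bigcup_kC_k$.
\end{proof}

\begin{remark}\label{rem:G}
Let $V$ be a $C^1$ solution on $[0,T)$. The relative energy inequality \cite{Lions,BDS} states that every subsolution from $u_0$ satisfies
\[
\|v(t)-V(t)\|\le e^{t\|\nabla V\|_\infty}\|u_0-V(0)\| .
\]
Hence $\tau(V(0))\ge T$. The set $\mathcal G$ of \cite{LMP} consists of those $u_0$ for which $e^{T\|\nabla V\|_\infty}\|u_0-V(0)\|$ can be made arbitrarily small by the choice of $V$. Since $V$ conserves energy, $\mathcal G\subset\{\tau\ge T\}$.
\end{remark}

After the rigidity time there is a great deal of freedom. The next proposition is proved in Appendix \ref{app:ci}.

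\begin{proposition}\label{prop:flex}
Let $\tau=\tau(u_0)<\infty$ and $E_0=\|u_0\|^2$. There are a subsolution $(v,R)$ from $u_0$ and a nondecreasing $g:(\tau,\infty)\to(0,\infty)$, with $\|v(t)\|^2\le E_0-g(t)$ for $t>\tau$, that have the following property.

Let $\eta>0$, and let $e$ be smooth on $(\tau,\infty)$ with $E_0-g\le e\le E_0$. Then there is an admissible weak solution $u\in C((\tau,\infty);\Ls)$ with $u=v$ on $[0,\tau]$ and
\[
\|u(t)\|^2=e(t),\qquad\|u(t)-v(t)\|_{H^{-1}}\le\eta\qquad(t>\tau).
\]
\end{proposition}

Thus every datum has an admissible weak solution that conserves energy at all times, except possibly at $t=\tau$. If $\tau=0$, there are infinitely many solutions in $C([0,\infty);\Ls)$ with constant energy (let $\eta\to0$), and infinitely many with strictly decreasing energy.

\section{Dissipative statistical solutions and their well-posedness}\label{sec:stat}

Fix $T\in(0,\infty)$. We recall the definition from \cite[Section 3]{LMP}, writing the equations for the correlation measures as integrals against $\mu_t$.

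\begin{definition}
Let $\bar\mu$ be a probability measure on $\Ls$. A weak-$*$ measurable family $(\mu_t)_{t\in[0,T)}$ of probability measures on $\Ls$, with $\int_0^T\!\int\|u\|\,d\mu_t\,dt<\infty$, is a \emph{statistical solution} with datum $\bar\mu$ if the following hold.
\begin{enumerate}
\item There are $C,L>0$ such that, for a.e.\ $s,t$, some coupling $\pi$ of $\mu_s$ and $\mu_t$ satisfies $\int\|u-v\|_{H^{-L}}\,d\pi\le C|t-s|$.
\item For all $k\ge1$ and all divergence-free $\varphi_1,\dots,\varphi_k\in C_c^\infty([0,T)\times\T^d)$,
\begin{multline}\label{eq:mom}
\int_0^T\!\!\int\sum_i\big(\ip{u}{\partial_t\varphi_i}+\ip{u\otimes u}{\nabla\varphi_i}\big)\prod_{j\ne i}\ip{u}{\varphi_j}\,d\mu_t\,dt\\
+\int\prod_i\ip{u}{\varphi_i(0)}\,d\bar\mu=0 .
\end{multline}
\end{enumerate}
It is \emph{dissipative} if every finite convex decomposition $\bar\mu=\sum\alpha_i\bar\mu_i$ extends to a weak-$*$ measurable decomposition $\mu_t=\sum\alpha_i\mu_{i,t}$ in which each $\mu_{i,t}$ satisfies \eqref{eq:mom} for $k=1$ with datum $\bar\mu_i$, and
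\[
\int\|u\|^2\,d\mu_{i,t}\le\int\|u\|^2\,d\bar\mu_i\qquad\text{for a.e.\ }t .
\]
\end{definition}

We identify solutions that agree for a.e.\ $t$. The time-integrated structure function is given by
\[
\mathcal S_r(\mu)^2=\int_0^T\!\!\int\fint_{B_r(0)}\|u(\cdot+y)-u\|^2\,dy\,d\mu_t(u)\,dt .
\]

\begin{theorem}\label{thm:main}
Let $\bar\mu$ be a probability measure on $\Ls$ with $\int\|u\|^k\,d\bar\mu<\infty$ for all $k$. There is a dissipative statistical solution with datum $\bar\mu$ whose mean energy is conserved for a.e.\ $t$. Moreover, the following are equivalent.
\begin{enumerate}
\item[(a)] $\bar\mu(\tau\ge T)=1$.
\item[(b)] The dissipative statistical solution with datum $\bar\mu$ is unique on $[0,T)$.
\item[(c)] Every such solution conserves its mean energy for a.e.\ $t$.
\item[(d)] $\mathcal S_r(\mu)\to0$ as $r\to0$, uniformly over all such solutions.
\end{enumerate}
If these hold, then $\mu_t=(S_t)_\#\bar\mu$. If they fail, there is a continuum of solutions.
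\end{theorem}

By Remark \ref{rem:G}, this contains the well-posedness theorem of \cite{LMP}.

\begin{proof}
\textbf{Step 1: Selection.}
Let $\mathcal W\subset C([0,T];H^{-1})$ be the set of admissible weak solutions restricted to $[0,T]$. It is a Borel set, because the $L^2$ norm and the quadratic term in \eqref{eq:sub} are pointwise limits of their Fourier truncations.

Suppose that $\mathcal A\subset\mathcal W$ is Borel, and that $\bar\mu$-a.e.\ $u_0$ is the initial value of an element of $\mathcal A$. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, a Borel map between Polish spaces has a universally measurable right inverse on the image of any Borel set. So we may choose $u\in\mathcal A$ with $u(0)=u_0$ as a $\bar\mu$-measurable function of $u_0$.

The laws $\mu_t$ of $u(t)$ form a dissipative statistical solution. Indeed,
\[
\|u(t)-u(s)\|_{H^{-L}}\le C\|u_0\|^2|t-s|\qquad\text{for }L>1+d/2,
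\]
and \eqref{eq:mom} follows from the product rule and Fubini's theorem. For $\mu_{i,t}$ take the law of $u(t)$ under $\bar\mu_i\ll\bar\mu$.

By Propositions \ref{prop:rigid} and \ref{prop:flex}, we may take for $\mathcal A$ the solutions that conserve energy a.e. This proves existence, and also (b)$\Rightarrow$(c). The implication (b)$\Rightarrow$(d) follows from dominated convergence.

\textbf{Step 2: (a) implies (b).}
Fix $T'<T$ and $\eta>0$. Choose a compact set $K\subset\{\tau\ge T\}$ with $\int_{K^c}\|u\|^2\,d\bar\mu\le\eta$. By Proposition \ref{prop:rigid}(b), each $u_*\in K$ has a radius $\delta>0$ such that every subsolution with $\|v(0)-u_*\|\le\delta$ and energy $(\|u_*\|+\delta)^2$ satisfies
\begin{equation}\label{eq:near}
\|v(t)-S_tu_*\|^2+|R_t|\le\eta\qquad\text{for a.e.\ }t\le T'.
\end{equation}
Cover $K$ by finitely many of these balls, with centres $u_1,\dots,u_J$. Partition $K$ into Borel sets $A_i$ contained in the respective balls, and put $A_0=K^c$. Let $\alpha_i=\bar\mu(A_i)$, and let $\bar\mu_i$ be $\bar\mu$ conditioned on $A_i$. We discard the sets of measure zero.

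Let $\mu_t=\sum\alpha_i\mu_{i,t}$ be the corresponding decomposition of any dissipative statistical solution. For $i\ge1$ put
\[
v_i=\int u\,d\mu_{i,t},\qquad R_i=\int(u-v_i)\otimes(u-v_i)\,d\mu_{i,t}.
\]
After modification on a null set of times and a restart at $T'$, this is a subsolution with $v_i(0)=\int u\,d\bar\mu_i$ and energy $\int\|u\|^2d\bar\mu_i$. So \eqref{eq:near} applies, and it says that
\[
\int\|u-S_tu_i\|^2\,d\mu_{i,t}\le\eta .
\]
Also $\alpha_0\int\|u\|^2\,d\mu_{0,t}\le\eta$. Hence
\[
W_2\Big(\mu_t,\ \alpha_0\delta_0+\sum_{i\ge1}\alpha_i\delta_{S_tu_i}\Big)^2\le2\eta\qquad\text{for a.e.\ }t\le T'.
\]
The second measure does not depend on the solution $\mu_t$. Since $\eta$ and $T'$ are arbitrary, the solution is unique. By Step 1 it equals $(S_t)_\#\bar\mu$.

\textbf{Step 3: If (a) fails, so do (c) and (d).}
Let $\mathcal A$ consist of those $u\in\mathcal W$ with
\[
\tau(u(0))\ge T\qquad\text{or}\qquad\int_0^T\|u\|^2\,dt<T\|u(0)\|^2 .
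\]
By Proposition \ref{prop:flex} every datum occurs, so Step 1 gives a solution that violates (c). Its convex combinations with a conservative solution form a continuum of distinct solutions.

Now let $\tau(u_0)<T$, and apply Proposition \ref{prop:flex} with $e=E_0$. For $t>\tau$ we get
\[
\|(I-P_N)u(t)\|^2=E_0-\|P_Nu(t)\|^2\ge g(t)-C(N,E_0)\,\eta .
\]
So there is $c>0$ such that, for every $N$, some $u\in\mathcal W$ with datum $u_0$ satisfies
\begin{equation}\label{eq:high}
\int_0^T\|(I-P_N)u\|^2\,dt\ge c .
\end{equation}
For fixed $c$, the data with this property form an analytic set, which is therefore $\bar\mu$-measurable. For some $c$ it contains a Borel set $A$ with $\bar\mu(A)>0$.

Given $r>0$, choose $N$ so large that $\fint_{B_r}|e^{ik\cdot y}-1|^2\,dy\ge1$ for $|k|_\infty>N$. Apply Step 1 to the set of $u\in\mathcal W$ that satisfy $u(0)\notin A$ or \eqref{eq:high}. The resulting solution has $\mathcal S_r(\mu)^2\ge c\,\bar\mu(A)$, so (d) fails.
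\end{proof}

\section{Numerical approximation of statistical solutions}\label{sec:num}

Let $\Delta=1/N$. Denote by $S^\Delta_tu_0$ the solution of the spectral hyper-viscosity scheme
\[
\partial_tu^\Delta+P_N\mathbf P\dv(u^\Delta\otimes u^\Delta)=-\epsilon_N|\nabla|^{2\ell}(Q_N*u^\Delta),\qquad u^\Delta(0)=P_Nu_0 .
\]
Here $\ell\ge1$ is fixed, $0\le\epsilon_N\to0$, and $0\le\widehat Q_N\le1$. The Monte Carlo algorithm of \cite{LMP} draws $n=n(N)$ independent samples $\bar u_i$ from $\bar\mu$ and returns
\[
\mu^\Delta_t=\frac1n\sum_{i=1}^n\delta_{S^\Delta_t\bar u_i}.
\]

\begin{theorem}\label{thm:conv}
Let $\bar\mu$ be as in Theorem \ref{thm:main}, and suppose that its dissipative statistical solution $\mu_t$ is unique on $[0,T)$. If $n(N)\to\infty$, then for every $T'<T$
\[
\lim_{\Delta\to0}\E\sup_{t\le T'}W_2(\mu^\Delta_t,\mu_t)^2=0 .
\]
In particular, $\E\int_0^TW_1(\mu^\Delta_t,\mu_t)\,dt\to0$.
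\end{theorem}

\begin{proof}
The scheme satisfies $\|u^\Delta(t)\|\le\|u_0\|$. For a fixed trigonometric polynomial $\varphi$ and large $N$, it satisfies \eqref{eq:sub} with $R=0$ up to an error $C_\varphi\epsilon_Nt\|u_0\|$. By Theorem \ref{thm:main}, Proposition \ref{prop:rigid}(b) and dominated convergence,
\[
\int\sup_{t\le T'}\|S^\Delta_tu_0-S_tu_0\|^2\,d\bar\mu\to0 .
\]
So we may replace $\mu^\Delta_t$ by $\frac1n\sum_i\delta_{S_t\bar u_i}$.

The paths $t\mapsto S_t\bar u_i$ are independent and identically distributed in the separable Banach space $C([0,T'];\Ls)$, with finite second moment. By the law of large numbers, their empirical law converges to their law in $W_2$, in mean square. Evaluation at time $t$ is $1$-Lipschitz, so the first claim follows. The second follows from it and the energy bound.
\end{proof}

Only consistency and energy stability of the scheme were used. When uniqueness fails, these two properties cannot give uniform decay of structure functions, because by Theorem \ref{thm:main} even the exact solutions lack it.

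\section{Rough initial data}\label{sec:rough}

For $H>0$, let $\gamma_H$ be the centred Gaussian measure on the mean-zero fields in $\Ls$ with covariance operator $(-\Delta)^{-H-d/2}$. Its energy spectrum decays like $|k|^{-2H-1}$. For $H<1$ it is the periodic, divergence-free fractional Brownian field of Hurst index $H$. The value $H=1/3$ gives the Kolmogorov spectrum.

\begin{theorem}\label{thm:gauss}
Let $d\ge2$, let $\bar u\in\Ls$ be smooth, and let $u_0=\bar u+u$, where $u$ has law $\gamma_H$.
\begin{enumerate}
\item[(a)] If $0<H<1$, then $\tau(u_0)=0$ almost surely.
\item[(b)] If $H>1$, then $\tau(u_0)>0$ almost surely, and $\tau(u_0)=\infty$ almost surely if $d=2$.
\end{enumerate}
\end{theorem}

In case (a), almost every sample is wild on every time interval. The law of $u_0$ has a continuum of dissipative statistical solutions on every $[0,T)$. The same holds after conditioning on any event of positive probability, such as a ball in $L^2$. In case (b) with $d=2$, the solution is unique for all time and the algorithm converges to it.

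A Borel subset $Y$ of a Banach space $X$ is \emph{prevalent} \cite{HSY} if some compactly supported probability measure $\nu$ on $X$ satisfies $\nu(Y-\bar u)=1$ for \emph{every} $\bar u\in X$. In finite dimensions this means that $Y$ has full Lebesgue measure. Below, $W^{\alpha,p}$ is the Bessel potential space.

\begin{theorem}\label{thm:prev}
Let $d\ge2$, $2\le p<\infty$, $\alpha\ge0$ and $X=W^{\alpha,p}\cap\Ls$.
\begin{enumerate}
\item[(a)] If $\alpha<1+d/p$, then $\{\tau=0\}$ is prevalent in $X$.
\item[(b)] If $\alpha>1+d/p$, then $\tau>0$ on all of $X$, and $\tau=\infty$ if $d=2$.
\end{enumerate}
\end{theorem}

In both theorems, the data in part (b) lie in some $C^{1,\beta}$. So (b) follows from the classical theory and Remark \ref{rem:G}.

The idea behind (a) is as follows. The energy that a subsolution has lost is a budget that it may spend on Reynolds stress. Spent at the point of greatest compression, the budget grows at a rate given by the maximal strain. If $\tau>0$, a tiny initial budget must stay tiny, and this forces the strain to be $O(1/t)$ at some small time $t$. That bound in turn prevents energy from travelling far. A localized shear flow hidden in the datum therefore survives for many turnover times, and its strain violates the bound.

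\subsection{Subsolutions that dissipate at the maximal rate}
For $v\in\Ls$ put
\[
\lambda(v)=\sup\Big\{\int v\cdot\dv\Sigma\,dx:\ \Sigma\text{ smooth, symmetric},\ \Sigma\ge0,\ \int\tr\Sigma\,dx=1\Big\}.
\]
This functional is weakly lower semicontinuous. When finite, it is the essential supremum of the largest eigenvalue of $-\nabla^sv$. Since $\nabla^sv$ is trace-free, $\lambda(v)\ge0$ and $|\nabla^sv|\le d\,\lambda(v)$. In particular $\|\nabla v\|=\sqrt2\,\|\nabla^sv\|\le C\lambda(v)$.

\begin{lemma}\label{lem:greedy}
Let $u_0\in\Ls$, $\delta>0$ and $E=\|u_0\|^2+\delta$. There are a subsolution $(v,R)$ with energy $E$ and $v(0)=u_0$, and a nondecreasing $\cD:[0,\infty)\to[\delta,E]$, such that $\|v(t)\|^2\le E-\cD(t)$ for all $t$, $|R_t|\le\cD(t)$ for a.e.\ $t$, and
\begin{equation}\label{eq:greedy}
2\int_s^t\lambda(v(t'))\,dt'\le\log\frac{\cD(t)}{\cD(s)}\qquad(0\le s<t).
\end{equation}
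\end{lemma}

\begin{proof}
Let $v\in P_N\Ls$ with $\|v\|^2\le E$. For $(x,\xi)\in\T^d\times\mathbb S^{d-1}$ put $f_v(x,\xi)=-\xi\cdot\nabla v(x)\,\xi$. This function has mean zero and maximum $\lambda(v)$. For $\beta>0$ define
\[
\Sigma_v(x)=\frac{\int_{\mathbb S^{d-1}}\xi\otimes\xi\,e^{\beta f_v(x,\xi)}\,d\xi}{\iint e^{\beta f_v}\,d\xi\,dx'},\qquad\Lambda(v)=-\int\Sigma_v:\nabla v\,dx .
\]
Then $\Sigma_v\ge0$ and $|\Sigma_v|=1$. The number $\Lambda(v)$ is the derivative of the convex function $\beta\mapsto\log\fint e^{\beta f_v}$, so
\[
\Lambda(v)\ge\beta^{-1}\log\fint e^{\beta f_v}\ge0 .
\]
For fixed $N$ the functions $f_v$ are uniformly Lipschitz. We can therefore fix $\beta=\beta_N$ so that $\Lambda(v)\ge\lambda(v)-1/N$ for all these $v$.

Solve the ordinary differential equation
\[
\partial_tv_N=-P_N\mathbf P\dv\big(v_N\otimes v_N+\cD_N\Sigma_{v_N}\big),\qquad\cD_N:=E-\|v_N\|^2,
\]
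with $v_N(0)=P_Nu_0$. Then $\cD_N(0)\ge\delta$ and $\cD_N'=2\Lambda(v_N)\cD_N$. So the solution is global, $\cD_N$ is nondecreasing, and \eqref{eq:greedy} holds for $v_N$ up to an error $2(t-s)/N$.

Apply Lemma \ref{lem:compact} with $R_N=\cD_N\Sigma_{v_N}$. By Helly's theorem we may also assume that $\cD_N(t)\to\cD(t)$ for every $t$. Lower semicontinuity and Fatou's lemma give $\|v(t)\|^2\le E-\cD(t)$ and \eqref{eq:greedy}.

Fatou's lemma also gives $\liminf_N\|\nabla v_N(t)\|<\infty$ for a.e.\ $t$. At such times a subsequence of $v_N(t)$ converges strongly, so $\|v(t)\|^2=E-\cD(t)$. Hence $|R_t|\le\cD(t)$ by \eqref{eq:en}.
\end{proof}

\subsection{A criterion for instantaneous non-uniqueness}
Fix $m\in(d+1,d+2)$ and put
\[
\jb{x}=(1+|x|^2)^{1/2},\qquad w(x)=\jb{x}^{-m},\qquad\|f\|_w^2=\int_{\R^d}|f|^2w\,dx .
\]
We regard periodic functions as functions on $\R^d$. If $f\ge0$ has period $L\ge1$, then
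\begin{equation}\label{eq:per}
\int_{\R^d}fw\,dx\le C\int_{[0,L]^d}f\,dx .
\end{equation}

The next lemma expresses the survival of a localized shear flow. It is proved in Appendix \ref{app:local}.

\begin{lemma}\label{lem:local}
For every $M>0$ there are $K\ge1$, $\varepsilon>0$ and a divergence-free $U\in C_c^\infty(B_1)$ with the following property. Let $K\le K'\le4K$ and $L\ge1$. Let $(b,Q,p)$ be an $L$-periodic solution of
\begin{equation}\label{eq:ER}
\partial_tb+\dv(b\otimes b+Q)+\nabla p=0,\qquad\dv b=0,\qquad Q=Q^T\ge0
\end{equation}
on $[0,K']\times\R^d$, with bounded spatial derivatives of every order $\ge0$. Let $\lambda(t)$ be measurable with $-\nabla^sb(t)\le\lambda(t)I$, and put $q(t)=\int_{[0,L]^d}\tr Q\,dx$. Then the following cannot all hold:
\begin{enumerate}
\item[(i)] $\int_s^{K'}\lambda\,dt\le M\log(K'/s)$ for all $s\in(0,K']$;
\item[(ii)] $\int_0^{K'}(1+\lambda)\,q\,dt\le2\varepsilon$;
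\item[(iii)] $\inf_{c\in\R^d}\|b(0)-c-U\|_w^2\le2\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:crit}
For every $m\in(d+1,d+2)$ and $B>0$ there are $\varepsilon>0$ and a divergence-free $U\in C_c^\infty(B_1)$ with the following property. Let $u_0\in\Ls$. Suppose that for every sufficiently small $\vartheta>0$ there are $x_0\in\T^d$, $r\in(0,1]$, $a>0$ and $c\in\R^d$ with
\begin{equation}\label{eq:scales}
\vartheta/4\le r/a\le\vartheta,\qquad a^2r^d\ge\vartheta^B,
\end{equation}
and
\begin{equation}\label{eq:copy}
\Big\|\frac{u_0(x_0+r\,\cdot)-c}{a}-U\Big\|_w^2<\varepsilon .
\end{equation}
Then $\tau(u_0)=0$.
\end{theorem}

\begin{proof}
Put $M=B+1$, and take $K,\varepsilon,U$ from Lemma \ref{lem:local}. Suppose that $\tau(u_0)>0$. Fix $t_1\in(0,\tau(u_0))$ so small that the hypothesis holds for all $\vartheta\le t_1$ and
\[
K^B(4K+1)\,t_1\le\varepsilon .
\]

\textbf{Step 1: Choice of a time.}
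Take $v,R,\cD$ from Lemma \ref{lem:greedy}, and write $\lambda(s)=\lambda(v(s))$. By Proposition \ref{prop:rigid}(b),
\[
\cD(t_1)\le\|u_0\|^2+\delta-\|v(t_1)\|^2\to0\qquad\text{as }\delta\to0 .
\]
Fix $\delta$ with $\cD(t_1)\le t_1^M$.

The function $\Phi(s)=2\int_0^s\lambda-M\log s$ is continuous on $(0,t_1]$ and tends to $+\infty$ as $s\to0$. Let $t\in(0,t_1]$ be a minimum point. For $s\le t$, the inequality $\Phi(t)\le\Phi(s)$ reads
\begin{equation}\label{eq:typeI}
2\int_s^t\lambda\le M\log(t/s).
\end{equation}
The inequality $\Phi(t)\le\Phi(t_1)$ reads $2\int_t^{t_1}\lambda\ge M\log(t_1/t)$. By \eqref{eq:greedy} this gives
\[
\cD(t)\le(t/t_1)^M\cD(t_1)\le t^M .
\]
Moreover $\cD(s)\le\cD(t)\exp(-2\int_s^t\lambda)$ for $s\le t$, so
\begin{equation}\label{eq:budget}
\int_0^t\cD\,ds\le t^{M+1},\qquad\int_0^t\lambda\cD\,ds\le t^M .
\end{equation}

\textbf{Step 2: Rescaling.}
Apply the hypothesis with $\vartheta=t/K$, and put $K'=ta/r\in[K,4K]$. Let $\rho_\kappa\ge0$ be a spatial mollifier and $v_\kappa=v*\rho_\kappa$. Then $v_\kappa$ solves \eqref{eq:ER} with stress
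\[
Q_\kappa=(R+v\otimes v)*\rho_\kappa-v_\kappa\otimes v_\kappa\ge0,
\]
and
\[
|Q_\kappa|\le\cD+\|v\|^2-\|v_\kappa\|^2,\qquad-\nabla^sv_\kappa\le\lambda I .
\]
Define
\[
b(s,y)=a^{-1}v_\kappa(rs/a,\,x_0+ry),\qquad Q(s,y)=a^{-2}Q_\kappa(rs/a,\,x_0+ry).
\]
This is a solution of \eqref{eq:ER} with period $2\pi/r$ and strain bound $(r/a)\lambda(rs/a)$.

Condition (i) of Lemma \ref{lem:local} follows from \eqref{eq:typeI}. For small $\kappa$, condition (iii) follows from \eqref{eq:copy} and \eqref{eq:per}. The integral in (ii) equals
\[
\frac1{a^2r^d}\int_0^t\Big(\frac ar+\lambda\Big)|Q_\kappa|\,ds .
\]
Since $\lambda\in L^1(0,t)$, the contribution of $\|v\|^2-\|v_\kappa\|^2$ tends to zero as $\kappa\to0$. By \eqref{eq:scales} and \eqref{eq:budget}, the contribution of $\cD$ is at most
\[
(K/t)^B(4K+1)\,t^M=K^B(4K+1)\,t\le\varepsilon .
\]
So (i)--(iii) all hold for small $\kappa$, contradicting Lemma \ref{lem:local}.
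\end{proof}

For $r\le1$ and $y\in\T^d$, let $U_{y,r}\in\Ls$ be the periodization of $U((\cdot-y)/r)$. Its periodic copies contribute little to \eqref{eq:copy}:
\begin{equation}\label{eq:copies}
\|U_{y,r}(y+r\,\cdot)-U\|_w^2\le C\sum_{k\ne0}|k/r|^{-m}\le Cr^m .
\end{equation}
In the rest of this section, constants may depend on $U$ and $\varepsilon$.

\subsection{Prevalence}

\begin{proof}[Proof of Theorem \ref{thm:prev}(a)]
Choose $\beta$ and $\gamma$ with
\[
\alpha-d/p<\beta<\gamma,\qquad0\le\gamma\le\alpha,\qquad\gamma<1 .
\]
Then $X\subset H^\gamma$ and $2\beta+d>0$. Fix $m\in(d+1,d+2)$ with $m>d+2\gamma$. Put $B=1+(2\beta+d)/(1-\beta)$, and take $U,\varepsilon$ from Theorem \ref{thm:crit}.

Let $r_j=2^{-j/(1-\beta)}$ and $a_j=r_j^\beta$, so that $r_j/a_j=2^{-j}$. For every small $\vartheta$, some pair $(r_j,a_j)$ satisfies \eqref{eq:scales}. Let $x_j$ be independent and uniformly distributed on $\T^d$, and let $\nu$ be the law of
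\[
\sum_{j\ge1}a_jU_{x_j,r_j}.
\]
The $j$-th term has norm at most $Cr_j^{\beta+d/p-\alpha}$ in $X$, so the series converges uniformly in the points $x_j$. Thus $\nu$ is supported on a continuous image of $(\T^d)^{\mathbb N}$, which is compact.

Fix $\bar u\in X$, and put
\[
u_0=\bar u+\sum_ia_iU_{x_i,r_i},\qquad f_j=u_0-a_jU_{x_j,r_j}.
\]
The field $f_j$ is independent of $x_j$, and is bounded in $H^\gamma$ uniformly in $j$ and in the sample. Therefore
\[
\E\,\|f_j(x_j+r_j\,\cdot)-f_j(x_j)\|_w^2\le Cr_j^{2\gamma}\int|y|^{2\gamma}w\,dy\le Cr_j^{2\gamma}.
\]
By Markov's inequality and \eqref{eq:copies}, condition \eqref{eq:copy} with $(x_0,r,a,c)=(x_j,r_j,a_j,f_j(x_j))$ fails with probability at most $Cr_j^{2(\gamma-\beta)}$ for large $j$. This is summable. By the Borel--Cantelli lemma and Theorem \ref{thm:crit}, $\tau(u_0)=0$ almost surely. The set $\{\tau=0\}$ is Borel by Proposition \ref{prop:rigid}(c).
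\end{proof}

The sum may be started at any index, so $\nu$ can be supported in an arbitrarily small ball. Thus every initial measure on $X$ with finite moments loses uniqueness after convolution with an arbitrarily small noise.

For $d=2$, the set $\{\tau=\infty\}$ contains the smooth fields, so it is a dense $G_\delta$ in $X$. Below the threshold, uniqueness is therefore generic in the sense of Baire, as in \cite{Gal}, while non-uniqueness is generic in the sense of prevalence.

\subsection{Fractional Gaussian fields}
We show that a typical sample already contains the required copies of $U$. The tool is the second moment method for a signal planted at a random location, which is standard in Gaussian detection problems \cite{IS}.

\begin{proof}[Proof of Theorem \ref{thm:gauss}(a)]
Fix $m\in(d+1,d+2)$ with $m>d+2H$. Put $B=1+(d+2H)/(1-H)$, and take $U,\varepsilon$ from Theorem \ref{thm:crit}. For $j\ge1$ let
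\[
r=2^{-j/(1-H)},\qquad A=j^{1/4},\qquad a=Ar^H .
\]
Then $r/a=2^{-j}j^{-1/4}$, so for every small $\vartheta$ some $j$ satisfies \eqref{eq:scales}.

Let $\mathcal B_j$ be the closed set of those $u$ for which $\bar u+u$ satisfies \eqref{eq:copy} for no choice of $x_0$ and $c$. By the Borel--Cantelli lemma it suffices to show that $\sum_j\gamma_H(\mathcal B_j)<\infty$.

\textbf{Step 1: Planting a copy of $U$ hardly changes the law.}
The Cameron--Martin inner product of $\gamma_H$ is $\ip{f}{g}_*=\ip{(-\Delta)^{H+d/2}f}{g}$. The fields $e_y=r^HU_{y,r}$ are smooth, divergence-free and of mean zero. Their correlation is
\[
\mathcal C(y):=\ip{e_0}{e_y}_*=\sum_{k\ne0}q_ke^{ik\cdot y},\qquad q_k=(2\pi)^{-d}r^d|rk|^{2H+d}|\widehat U(rk)|^2,
\]
where $\widehat U$ is the Fourier transform on $\R^d$. We have $\sum q_k\le C$ and $0\le q_k\le Cr^d$. Hence
\[
|\mathcal C|\le C,\qquad\fint\mathcal C=0,\qquad\fint\mathcal C^2\le Cr^d .
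\]
Let $y$ be uniform on $\T^d$ and independent of $u$. By the Cameron--Martin formula \cite{Bog}, the law of $u+Ae_y$ has density
\[
Z(u)=\fint_{\T^d}\exp\big(A\ip{u}{e_y}_*-\tfrac12A^2\mathcal C(0)\big)\,dy
\]
with respect to $\gamma_H$. Consequently
\[
\E(Z-1)^2=\fint\big(e^{A^2\mathcal C}-1-A^2\mathcal C\big)\,dy\le CA^4e^{CA^2}r^d=Cje^{C\sqrt j}r^d .
\]
The square roots of these numbers are summable in $j$.

\textbf{Step 2: The planted copy dominates locally.}
For fixed $y$ put
\[
\mathcal N_y=r^{-2H}\|u_0(y+r\,\cdot)-u_0(y)\|_w^2,\qquad u_0=\bar u+u .
\]
Since $H<1$, we have $\E|u_0(y+z)-u_0(y)|^2\le C|z|^{2H}$ for all $z\in\R^d$. The equivalence of Gaussian moments and Minkowski's inequality give
\[
(\E\mathcal N_y^4)^{1/4}\le C\int|z|^{2H}w\,dz\le C .
\]
Suppose that $u+Ae_y\in\mathcal B_j$. Taking $x_0=y$ and $c=u_0(y)$ in \eqref{eq:copy} and using \eqref{eq:copies}, we find $\mathcal N_y\ge\varepsilon A^2/4$ for large $j$. This has probability at most $CA^{-8}=Cj^{-2}$. Therefore
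\[
\gamma_H(\mathcal B_j)\le\E[Z\mathbf 1_{\mathcal B_j}]+\E|Z-1|\le Cj^{-2}+\E|Z-1|,
\]
which is summable.
\end{proof}

\section{Discussion}

Dissipative statistical solutions exist for all initial measures with finite moments, and the rigidity time decides exactly when they are unique. For typical data the dividing line is Lipschitz regularity. In particular, the admissibility criterion of \cite{LMP} does not select a solution for the periodic analogues of the fractional Brownian data computed there. If those computations converge, the limit is singled out by some property beyond the ones in the definition.

Three questions are not settled here.
\begin{itemize}
\item We do not treat the endpoints $H=1$ and $\alpha=1+d/p$.
\item We neither prove nor disprove that the spectral viscosity approximations are compact when $\bar\mu(\tau<T)>0$. Theorem \ref{thm:main} shows only that a proof would have to use more than consistency and energy stability.
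\item The subsolutions of Lemma \ref{lem:greedy} may move energy across the torus instantly. Our results therefore concern the global energy inequality. They say nothing about uniqueness under the local energy inequality or in H\"older classes.
\end{itemize}

\appendix

\section{Proof of Proposition \ref{prop:flex}}\label{app:ci}

The strategy of restarting, averaging, mollifying at a time-dependent scale and then applying convex integration is that of \cite{DW}. We arrange it so that it begins exactly at time $\tau$ and gives a prescribed energy. The perturbation step is a variant of those in \cite{Nash,DS}.

For a mean-zero field $f$ and $\psi=\Delta^{-1}f$, put $\cR f=2\nabla^s\psi-(\dv\psi)I$. Then $\cR f$ is symmetric and $\dv\cR f=f$. The operator $\cR$ is bounded from $H^{-1}$ to $L^2$, and is a convolution with an integrable kernel. The \emph{total energy} of a pair $(v,R)$ at time $t$ is $\|v(t)\|^2+\int\tr R(t)\,dx$.

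\begin{lemma}\label{lem:nash}
Let $J$ be an open interval, and let $(v,R)$ be a smooth solution of \eqref{eq:ER} on $J\times\T^d$ with $R>0$. For every continuous $\epsilon:J\to(0,\infty)$ there is another such solution $(v',R')$, with the same total energy at each time, such that
\[
|R'_t|\le\epsilon(t),\qquad\|v'(t)-v(t)\|_{H^{-1}}\le\epsilon(t).
\]
\end{lemma}

\begin{proof}
Choose a smooth $c(t)>0$ with $R>cI$ and $|2cI|\le\epsilon$. Near any positive definite matrix, all symmetric matrices are combinations of fixed rank-one matrices with positive coefficients that depend linearly on the matrix. A partition of unity therefore gives a locally finite decomposition
\[
R-cI=\sum_ja_j^2\,\xi_j\otimes\xi_j .
\]
Here the $\xi_j$ are constant unit vectors, and each $a_j$ is smooth and supported in the product of a compact interval $J_j$ and a small ball. The family $(J_j)$ is locally finite in $J$.

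We claim that any one term $a^2\xi\otimes\xi$ can be removed. Precisely, for any smooth solution $(v,R)$ there are smooth $z$ and $\Sigma$, supported in the time interval of $a$, such that
\[
(v+z,\ R-a^2\xi\otimes\xi+\Sigma)
\]
solves the momentum and divergence equations with the same total energy, and $\sup_t\|z\|_{H^{-1}}+\|\Sigma\|_\infty$ is as small as we like.

Granting this, remove the terms one after another, with errors at most $2^{-j-1}\min_{J_j}\min(c,\epsilon)$. Only finitely many steps affect each compact time interval, and the final stress lies between $cI/2$ and $3cI/2$. This proves the lemma.

To prove the claim, take a unit vector $\zeta\perp\xi$ and $\eta>0$. Choose finitely many smooth $\chi_1,\chi_2,\dots$, with overlap bounded in terms of $d$, such that $\sum\chi_k^2=1$ on the support of $a$ and $|v-v_k|\le\eta$ on the support of $\chi_k$, for constant vectors $v_k$. Put $\hat a_k=\sqrt2\,a\chi_k$ and $\psi_k=kN\zeta\cdot(x-tv_k)$, and define
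\[
z=\dv\sum_k\frac{\hat a_k\sin\psi_k}{kN}(\xi\otimes\zeta-\zeta\otimes\xi)=\sum_k\hat a_k\,\xi\cos\psi_k+O(1/N).
\]
This field is divergence-free. Since $\xi\cdot\nabla\psi_k=0$ and $(\partial_t+v\cdot\nabla)\psi_k=kN\zeta\cdot(v-v_k)$, we obtain
\[
\partial_tz+\dv(v\otimes z+z\otimes v+z\otimes z-a^2\xi\otimes\xi)=\dv(\Sigma_1+\Sigma_2)+G .
\]
Here
\[
\Sigma_1=\sum_k\hat a_k\,\zeta\cdot(v-v_k)\cos\psi_k\,(\xi\otimes\zeta+\zeta\otimes\xi)=O(\eta),
\]
and $\Sigma_2=O(1/N)$ is symmetric.

The field $G$ has mean zero. It is a finite sum of fixed smooth amplitudes, multiplied by bounded functions of $(t,N)$ and by $e^{ilN\zeta\cdot x}$ with integers $l\ne0$. For the quadratic term this uses $\sum\hat a_k^2=2a^2$ and the fact that the frequencies $kN$ are distinct. So $G(t)$ is bounded and tends weakly to zero as $N\to\infty$, uniformly in $t$. Hence $\cR G\to0$ uniformly.

For the same reason $\|z\|_{H^{-1}}$, $\ip{v}{z}$ and $\int(|z|^2-a^2)\,dx$ tend to zero uniformly in $t$. Take
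\[
\Sigma=-\Sigma_1-\Sigma_2-\cR G+c_1(t)I,
\]
where the small function $c_1$ restores the total energy. Choosing $\eta$ small and then $N$ large proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
\textbf{Step 1: An energy gap.}
Choose times $t_n\ge\tau$ with $t_n\to\tau$, and subsolutions $v_n$ from $u_0$ with $\|v_n(t_n)\|^2=E_0-\delta_n<E_0$. Restart $v_n$ at $t_n$, and let $(v,R)$ be the convex combination with weights $2^{-n}$. Its total energy is at most $E_0-g_0(t)$, where
\[
g_0(t)=\sum_{t_n<t}2^{-n}\delta_n>0\qquad(t>\tau).
\]
Put $g(t)=\frac12g_0(\frac{t+\tau}2)$.

\textbf{Step 2: Smoothing.}
Let $(\chi_k)$ be a locally finite partition of unity on $(\tau,\infty)$ with compact supports. Let $(v^k,M^k)$ be a space-time mollification of $(v,\,v\otimes v+R)$, at a scale so small that for $t$ in the support of $\chi_k$ it involves only times after $(t+\tau)/2$. Put
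\[
\tilde v=\sum\chi_kv^k,\qquad\tilde M=\sum\chi_kM^k .
\]
Then $\tilde M\ge\tilde v\otimes\tilde v$ and $\int\tr\tilde M\le E_0-2g(t)$. For a suitable pressure,
\[
\partial_t\tilde v+\dv\tilde M+\nabla\tilde p=f:=\sum\chi_k'v^k=\sum\chi_k'(v^k-v).
\]
The field $f$ is smooth and has mean zero. Since $v$ is continuous in $H^{-1}$, we can choose the scales so that $\|f(t)\|_{H^{-1}}$ and $\|\tilde v(t)-v(t)\|_{H^{-1}}$ lie below any given positive continuous function of $t$. With a small smooth $c(t)>0$, set
\[
\tilde R=\tilde M-\tilde v\otimes\tilde v-\cR f+(|\cR f|^2+c^2)^{1/2}I>0 .
\]
Then $(\tilde v,\tilde R)$ is a smooth solution of \eqref{eq:ER}. We can arrange that its total energy is less than $E_0-g(t)$ and that
\[
\|\tilde v(t)-v(t)\|_{H^{-1}}\le\tfrac12\epsilon(t),\qquad\epsilon(t):=\min(1,\eta,t-\tau).
\]
Adding a positive multiple of $I$ to $\tilde R$ makes the total energy equal to $e(t)$.

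\textbf{Step 3: Iteration.}
Starting from $(u^0,R^0)=(\tilde v,\tilde R)$, apply Lemma \ref{lem:nash} repeatedly, with tolerance
\[
\frac{2^{-n-2}\,\epsilon(t)}{1+\|u^n(t)\|_{H^1}}
\]
at step $n$. For $n\ge1$,
\[
\|u^{n+1}-u^n\|^2=|R^n|-|R^{n+1}|-2\ip{u^n}{u^{n+1}-u^n}\le2^{-n}.
\]
So $u^n$ converges in $L^2$, uniformly in $t$, and $|R^n|\to0$. The limit $u\in C((\tau,\infty);\Ls)$ is a weak solution with
\[
\|u(t)\|^2=e(t),\qquad\|u(t)-v(t)\|_{H^{-1}}\le\epsilon(t).
\]
In particular $u(t)\rightharpoonup v(\tau)$ as $t\downarrow\tau$. Since $R=0$ before time $\tau$, extending $u$ by $v$ on $[0,\tau]$ gives the required solution.
\end{proof}

\section{Proof of Lemma \ref{lem:local}}\label{app:local}

We use a weighted relative energy in a moving frame. Local energy estimates under a strain bound of order $1/t$ also underlie the work of Chae and Wolf \cite{CW} on Type I blow-up. Here $L^2$ norms are taken over $\R^d$, and $C$ depends only on $d$ and $m$.

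\textbf{Step 1: The profile.}
Fix a nonzero $\chi\in C_c^\infty(B_1)$, depending only on $d$. For large $n$ put
\[
\psi=n^{-2}\chi(x)\cos(nx_2),\qquad U=(\partial_2\psi,-\partial_1\psi,0,\dots,0).
\]
Then $U_1$ and $\partial_1U$ are $O(n^{-1})$, while $U_2=O(n^{-2})$ and $\partial_2U=O(1)$. Hence
\begin{equation}\label{eq:U}
\begin{gathered}
\|U\|_{C^1}\le C,\qquad\|U\cdot\nabla U\|_{L^2}\le Cn^{-2},\\
\|\Delta U\|_{L^2}\le Cn,\qquad\|\nabla^sU\|_{L^2}\ge C^{-1}.
\end{gathered}
\end{equation}
Put $\varepsilon=n^{-4}$. We will choose $K$ in terms of $M$, and then $n$ in terms of $M$ and $K$. Suppose that (i)--(iii) hold.

\textbf{Step 2: The energy identity.}
Define $X(t)$ by $X(0)=0$ and
\[
X'=c(t):=\frac{\int(b(t,x+X)-U(x))\,w\,dx}{\int w\,dx}.
\]
Put
\[
\tilde b=b(t,x+X)-c,\qquad z=\tilde b-U,\qquad\cE(t)=\|z(t)\|_w^2 .
\]
Then $\dv z=0$ and $\int zw=0$. Also $\cE(0)\le2\varepsilon$, because the weighted mean minimizes the expression in (iii).

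Let $\tilde Q$ and $\tilde p$ be the translates of $Q$ and $p$, and let $F=\tilde b\otimes\tilde b+\tilde Q$. Then
\[
\partial_tz+\dv F+\nabla\tilde p+c'=0,\qquad\Delta\tilde p=-\dv\dv F .
\]
Put $g=\dv(wz)=z\cdot\nabla w$. It satisfies
\begin{equation}\label{eq:moments}
\int g\,dx=0,\qquad\int x\,g\,dx=-\int wz\,dx=0 .
\end{equation}
Let $h=\Gamma*g$, where $\Gamma$ is the fundamental solution of the Laplacian. The field $\nabla h$ is the gradient part of $wz$, so
\begin{equation}\label{eq:hL2}
\|\nabla h\|_{L^2}+\|\nabla^2h\|_{L^2}\le C\cE^{1/2}.
\end{equation}

Since $z$ is bounded, $g$ decays like $|x|^{-m-1}$. As $g$ has mean zero, $|h|+|x||\nabla h|=O(|x|^{1-d})$. Step 4 shows that $\nabla^2h$ is integrable. We may therefore test the pressure equation with cut-offs of $h$ and pass to the limit, which gives $\int\tilde pg=-\int F:\nabla^2h$. The term $c'$ drops out because $\int wz=0$. Thus, for a.e.\ $t$,
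\begin{equation}\label{eq:id}
\tfrac12\cE'=\int F:\big(\nabla(wz)-\nabla^2h\big)\,dx .
\end{equation}

\textbf{Step 3: A bound that is sublinear in the strain.}
For $x\in\R^d$ and $\xi\in B_1$ put
\[
z_x(\xi)=\jb{x}^{-1}z\big(x+\tfrac12\jb{x}\xi\big),\qquad G=\sup_x\|z_x\|_{C^{1/2}(B_1)} .
\]
Since $m<d+2$,
\[
\|z_x\|_{L^2(B_1)}^2\le C\jb{x}^{m-d-2}\cE\le C\cE .
\]
Also $|\nabla^sz_x|\le C(1+\lambda)$.

Assume that $\cE\le1$. Korn's inequality in $W^{1,4d}(B_1)$ and Morrey's embedding give $\|z_x\|_{C^{3/4}(B_1)}\le C(1+\lambda)$. Interpolating with the $L^2$ bound,
\begin{equation}\label{eq:G}
G\le C(1+\lambda)^\theta,\qquad\theta=\frac{2d+2}{2d+3}<1 .
\end{equation}
Note also that $|z(x)|\le G\jb{x}$.

\textbf{Step 4: The pressure.}
We claim that
\begin{equation}\label{eq:press}
|\nabla^2h(x)|\le CG\,w(x).
\end{equation}
We have $|g|\le CGw$, and
\[
|g(y)-g(x)|\le CG\,w(x)\Big(\frac{|y-x|}{\jb{x}}\Big)^{1/2}\qquad\text{for }|y-x|\le\jb{x}/2 .
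\]
Write
\[
\nabla^2h(x)=\frac{g(x)}dI+\mathrm{p.v.}\!\int\mathcal K(x-y)g(y)\,dy,
\]
where $\mathcal K=\nabla^2\Gamma$ is homogeneous of degree $-d$ and has mean zero on spheres. By the H\"older bound, the ball $|y-x|\le\jb{x}/2$ contributes at most $CGw(x)$. If $|x|\le2$, the rest contributes at most $CG$.

Now let $|x|>2$. The part of the rest with $|y|>|x|/4$ contributes at most
\[
C|x|^{-d}\int_{|y|>|x|/4}|g|\,dy\le CG|x|^{-m}.
\]
For $|y|\le|x|/4$, expand
\[
\mathcal K(x-y)=\mathcal K(x)-y\cdot\nabla\mathcal K(x)+O(|y|^2|x|^{-d-2}).
\]
By \eqref{eq:moments} and $m>d+1$, the integrals of $g$ and $yg$ over $|y|\le|x|/4$ are $O(G|x|^{d-m})$ and $O(G|x|^{d+1-m})$. Since $m<d+2$, the integral of $|y|^2|g|$ over this ball is $O(G|x|^{d+2-m})$. Each of the three terms thus contributes $O(G|x|^{-m})$, which proves \eqref{eq:press}.

\textbf{Step 5: Gronwall's inequality.}
We estimate the terms of \eqref{eq:id}. Integrating by parts and using \eqref{eq:U},
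\begin{align*}
\int\tilde b\otimes\tilde b:\nabla(wz)&=\tfrac12\int|z|^2\,\tilde b\cdot\nabla w-\int wz\cdot(z\cdot\nabla U+U\cdot\nabla U)\\
&\le C(1+G)\cE+Cn^{-2}\cE^{1/2}.
\end{align*}
In $\int\tilde b\otimes\tilde b:\nabla^2h$ we substitute $\tilde b=z+U$.
\begin{itemize}
\item The term quadratic in $z$ is at most $CG\cE$ in absolute value, by \eqref{eq:press}.
\item The cross terms are supported in $B_1$, and are at most $C\cE$ by \eqref{eq:hL2}.
\item The remaining term is $-\int(U\cdot\nabla U)\cdot\nabla h$, which is at most $Cn^{-2}\cE^{1/2}$ in absolute value.
\end{itemize}
Finally, $\tilde Q$ is symmetric and positive semidefinite, and
\[
|\nabla^s(wz)|+|\nabla^2h|\le C(1+\lambda+G)\,w .
\]
By \eqref{eq:per}, the stress contributes at most $C(1+\lambda+G)q$. Together with \eqref{eq:G}, this shows that as long as $\cE\le1$,
\[
\cE'\le C(1+\lambda^\theta)\,\cE+Cn^{-4}+C(1+\lambda)\,q .
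\]
Apply (i) and H\"older's inequality on the intervals $[2^{-j-1}K',2^{-j}K']$. Since $\theta<1$,
\[
\int_0^{K'}\lambda^\theta\,dt\le\sum_{j\ge0}(2^{-j}K')^{1-\theta}\big(M(j+1)\log2\big)^\theta\le C_{M,K}.
\]
Gronwall's inequality and (ii) now give $\cE\le C_{M,K}n^{-4}$. For large $n$ this is less than $1$, so by continuity the bound holds on all of $[0,K']$.

\textbf{Step 6: The strain persists.}
By \eqref{eq:U}, at each time,
\[
C\lambda\ge\int\nabla^s\tilde b:\nabla^sU\,dx=\|\nabla^sU\|_{L^2}^2-\tfrac12\int z\cdot\Delta U\,dx\ge C^{-1}-C_{M,K}\,n^{-1}.
\]
So there is $c_0>0$, depending only on $d$ and $m$, such that $\lambda\ge c_0$ on $[0,K']$ once $n$ is large in terms of $M$ and $K$. Then (i) with $s=K'/2$ gives $c_0K/2\le M\log2$. Choosing first $K\ge1$ with $K>2M\log2/c_0$, and then $n$, we reach a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{Bog} V.~I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.

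\bibitem{BDS} Y.~Brenier, C.~De Lellis and L.~Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, \emph{Comm. Math. Phys.} 305 (2011), 351--361.

\bibitem{CW} D.~Chae and J.~Wolf, Energy concentrations and Type I blow-up for the 3D Euler equations, \emph{Comm. Math. Phys.} 376 (2020).

\bibitem{CZZ} A.~Cheskidov, Z.~Zeng and D.~Zhang, Admissible solutions of the Euler equations, arXiv:2610.22491, 2026.

\bibitem{DRS} S.~Daneri, E.~Runa and L.~Sz\'ekelyhidi Jr., Non-uniqueness for the Euler equations up to Onsager's critical exponent, arXiv:2004.00391, 2020.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem{DW} J.~Demmel and E.~Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427, 2026.

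\bibitem{DM} R.~J. DiPerna and A.~J. Majda, Oscillations and concentrations in weak solutions of the incompressible fluid equations, \emph{Comm. Math. Phys.} 108 (1987), 667--689.

\bibitem{FLM} U.~S. Fjordholm, S.~Lanthaler and S.~Mishra, Statistical solutions of hyperbolic conservation laws: foundations, \emph{Arch. Ration. Mech. Anal.} 226 (2017), 809--849.

\bibitem{Gal} L.~Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100, 2026.

\bibitem{HSY} B.~R. Hunt, T.~Sauer and J.~A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{IS} Yu.~I. Ingster and I.~A. Suslina, \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}, Springer, 2003.

\bibitem{Kec} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LMP} S.~Lanthaler, S.~Mishra and C.~Par\'es-Pulido, Statistical solutions of the incompressible Euler equations, arXiv:1909.06615, 2019.

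\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}, Oxford University Press, 1996.

\bibitem{MB} A.~J. Majda and A.~L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2001.

\bibitem{Men} F.~Mengual, Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{MS} F.~Mengual and L.~Sz\'ekelyhidi Jr., Dissipative Euler flows for vortex sheet initial data without distinguished sign, arXiv:2005.08333, 2020.

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Sze} L.~Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011), 1063--1066.

\bibitem{SW} L.~Sz\'ekelyhidi Jr. and E.~Wiedemann, Young measures generated by ideal incompressible fluid flows, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 333--366.

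\bibitem{WW} R.~Wagner and E.~Wiedemann, Statistical solutions of the two-dimensional incompressible Euler equations in spaces of unbounded vorticity, \emph{J. Funct. Anal.} 284 (2023).

\end{thebibliography}

\end{document}
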